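\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\om}{\omega}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\hra}{\hookrightarrow}
\newcommand{\LCH}{\operatorname{LCH}}

\title[Symplectic embeddings between hypersurface complements]{Symplectic embeddings between hypersurface complements in projective space}
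\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_{\bd}$ be the complement in $\CP^n$ of generic hypersurfaces of degrees $\bd=(d_1,\ldots,d_k)$. For every $n\ge 2$, we prove that $X_{\bd}$ embeds symplectically into $X_{\bd'}$, after rescaling, if and only if each entry of $\bd'$ is a nonnegative integer combination of the entries of $\bd$. This settles the symplectic case of the embedding problem of Ganatra and Siegel. We do this by first constraining the discs bounded by a Lagrangian sphere with one double point in $\CP^n$, and then placing such spheres next to each of the hypersurfaces. The same argument shows that $\CP^n$ is the only projective manifold having a sufficiently positive divisor complement that embeds into $\CP^n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivating examples}

Let $Q\subset\CP^n$ be a smooth quadric, where $n\ge 2$. Up to deformation, the complement of a neighborhood of $Q$ is the unit cotangent bundle of $\mathbb{RP}^n$. It fits into the complement of a smooth hypersurface of any even degree $2m$, as one sees by taking a small smoothing of the divisor $mQ$. It does not fit into $\C^n$, the complement of a hyperplane, since by Gromov's theorem $\C^n$ contains no closed exact Lagrangian.

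Now let us also remove a generic cubic $C$, and call the result $X_{(2,3)}$. Smoothing the divisors $aQ+bC$, we find that $X_{(2,3)}$ fits into the complement of a smooth hypersurface of every degree $d'\ge 2$. This leaves the question of whether it fits into $\C^n$. The previous argument no longer applies, because $H^1(X_{(2,3)};\R)\ne 0$ and so a symplectic embedding need not be exact. Indeed, if we had removed a hyperplane instead of a cubic, there would be an obvious embedding.

The following picture suggests that the answer is negative. Let $\tau_Q$ and $\tau_C$ be small holomorphic discs transverse to $Q$ and $C$. The class of a line is represented by $2\tau_Q+3\tau_C$ together with a surface lying in $X_{(2,3)}$. Suppose we are given a second symplectic embedding of $X_{(2,3)}$ into $\CP^n$, missing a hypersurface $D'$. Suppose also that the two boundary circles again bound discs $\tau'_Q$ and $\tau'_C$, with the same Maslov indices as before and meeting $D'$ nonnegatively. Capping off the same surface with the new discs gives a line, so that
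\begin{equation}\label{intro-eq}
\deg D'=2(\tau'_Q\cdot D')+3(\tau'_C\cdot D').
\end{equation}
This rules out $\deg D'=1$.

The difficulty is to produce the new discs. To do so, we degenerate a hypersurface so that it acquires a node. Next to the node there is a Lagrangian sphere with one double point, and the small transverse disc can be replaced by a disc bounded by this sphere. The sphere lies in the complement, so it is carried along by any symplectic embedding. This works in every degree except $1$, in agreement with the example of a hyperplane above.

\subsection{Formulation of the main result}

For a tuple of positive integers $\bd=(d_1,\ldots,d_k)$, let $X_{\bd}$ be the Liouville domain obtained from $\CP^n$ by removing a neighborhood of $k$ smooth hypersurfaces of degrees $d_1,\ldots,d_k$ in general position (see Sec.\ \ref{complements-sec}). We write $X\hra X'$ if there is an embedding $\iota:X\to X'$ with $\iota^*\om'=c\,\om$ for some constant $c>0$, and we call $\iota$ a \emph{symplectic embedding}. No exactness is required.

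Ganatra and Siegel \cite[Problem 1.4]{GS} asked for which $\bd$ and $\bd'$ there is a symplectic, a Liouville, or a Weinstein embedding of $X_{\bd}$ into $X_{\bd'}$. Their main theorem answers the Liouville and Weinstein versions in a range of degrees, using rational curves with a local tangency constraint. A related obstruction to exact cobordisms was found by Moreno and Zhou \cite{MZ}.

For symplectic embeddings, the best previous result known to us is \cite[Cor.\ 1.18]{GS}. It says that when $\sum d_i$ and $\sum d'_j$ are at least $n+1$, the relation $X_{\bd}\hra X_{\bd'}$ forces $\gcd(\bd)$ to divide $\gcd(\bd')$, and that the converse holds if $\gcd(\bd)$ is an entry of $\bd$. It is obtained by passing to a subdomain with $b_1=0$, where every embedding is exact, and it gives no obstruction when $\gcd(\bd)=1$.

Our main result solves the symplectic version for all $\bd$ and $\bd'$. Let us set
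$$\langle\bd\rangle:=\Z_{\ge0}\,d_1+\ldots+\Z_{\ge0}\,d_k.$$

\begin{thm}\label{main-thm}
Let $n\ge 2$. Then $X_{\bd}\hra X_{\bd'}$ if and only if every entry of $\bd'$ belongs to $\langle\bd\rangle$.
\end{thm}

For example, $X_{(3,5)}$ embeds into $X_{(6)}$ and into $X_{(8)}$, but not into $X_{(7)}$. Taking $\bd'=(1)$, we get the following.

\begin{cor}
For $n\ge2$, one has $X_{\bd}\hra\C^n$ if and only if $d_i=1$ for some $i$.
\end{cor}

For $n=1$ all the $X_{\bd}$ are planar domains, and they all embed into one another.

The proof also applies to other ambient varieties. Given a smooth complex projective variety $M$ with a very ample line bundle $L$, let $X_{\bd}(M,L)$ be the complement of a neighborhood of generic divisors $D_i\in|L^{d_i}|$.

\begin{thm}\label{general-thm}
Let $\dim M=n\ge2$. Assume that all $d_i\ge 2$ if $n$ is odd, and that all $d_i\ge4$ if $n$ is even. If $X_{\bd}(M,L)\hra\CP^n$, then $M\simeq\CP^n$.
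\end{thm}

\subsection{Lagrangian spheres with one double point}

By a \emph{nodal sphere} we mean a Lagrangian immersion of $S^n$ with exactly one double point, at which the two branches are transverse. A \emph{teardrop} is a disc with boundary on a nodal sphere that switches branches once at the double point. It has an area and an integer degree (see Sec.\ \ref{teardrop-sec}). The usual teardrop of the Whitney sphere in $\C^n$ has positive area and degree $n$. We derive both theorems above from the following statement.

\begin{thm}\label{teardrop-thm}
For $n\ge2$, every nodal sphere in $\CP^n$ bounds a teardrop of nonnegative area whose degree is $1$ or $n$.
\end{thm}

For nodal spheres in $\C^n$ this dichotomy follows from the duality theorem of Ekholm, Etnyre and Sabloff \cite{EESa}. Such spheres were studied by Ekholm and Smith \cite{ES}, and degree $1$ does occur for odd $n$ by \cite{EEMS}. We reduce Theorem \ref{teardrop-thm} to \cite{EESa} by lifting to $S^{2n+1}$, in the spirit of Biran and Cieliebak \cite{BC}. Comparing Maslov classes modulo $2n+2$ in $\CP^n$ goes back to Seidel \cite{Sei-graded}. To turn an inequality for areas into an inequality for intersection numbers, we use a K\"ahler version of the inflation of Lalonde and McDuff \cite{LM}.

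Holomorphic curves enter only through two quoted results. One is Theorem \ref{LCH-thm} on Legendrian contact homology. The other is Theorem \ref{CM-thm} of Cieliebak and Mohnke, which is needed only when $n=2$ and some $d_i$ equals $3$.

\medskip
\noindent
{\it Conventions}. Throughout, $n\ge2$. The Fubini--Study form $\FS$ gives area $1$ to a line. We normalize $d^c$ so that the curvature form of a Hermitian line bundle is $-dd^c\log\|s\|^2$, where $s$ is a nonvanishing local holomorphic section. Chains are piecewise smooth and have integer coefficients, and $\om(\si)$ stands for $\int_\si\om$. References to \cite{GS} use the numbering of the arXiv version.

\section{Preliminaries}

\subsection{Divisor complements}\label{complements-sec}

Let $M$ be a smooth projective variety of dimension $n$, and let $L$ be a very ample line bundle with a Hermitian metric whose curvature $\om$ is a K\"ahler form. Let $s_i\in H^0(M,L^{d_i})$, $i=1,\ldots,k$, be sections whose zero loci $D_i$ are smooth and cross normally. Set $D=\bigcup D_i$ and
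$$\psi=-\frac{1}{d_1+\ldots+d_k}\sum_i\log\|s_i\|^2 .$$
On $M\setminus D$ we have $dd^c\psi=\om$. The function $\psi$ is exhausting and has a compact critical set. Hence, for large $C$, the set
$$X=X_{\bd}(M,L):=\{\psi\le C\}$$
is a Liouville domain and a deformation retract of $M\setminus D$. Its Liouville deformation class does not depend on $C$, on the metric, or on the sections (see \cite[Sec.\ 4]{Sei-biased}, \cite[Sec.\ 2]{GS}). We set $X_{\bd}=X_{\bd}(\CP^n,\mathcal{O}(1))$.

Deformation equivalent Liouville domains have symplectomorphic completions \cite[Prop.\ 11.8]{CE}. The negative Liouville flow takes any compact subset of a completion into the domain, while rescaling the form. Therefore, the relation $\hra$ depends only on deformation classes, and we may choose the metric and the sections as we please. In particular, $X\hra X_{\bd'}$ if and only if $X\hra(\CP^n\setminus D',\FS)$ for some normal crossing divisor $D'$ with smooth components of degrees $\bd'$.

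Each $D_i$ is connected, since $n\ge2$. By duality, the intersection numbers with the $D_i$ give an isomorphism
\begin{equation}\label{H2-eq}
H_2(M,X)\simeq H^{2n-2}(D)\simeq\Z^k .
\end{equation}
We denote the standard basis by $e_1,\ldots,e_k$.

\subsection{Teardrops and their degrees}\label{teardrop-sec}

A \emph{phase} of a Lagrangian plane $P=U\R^n\subset\C^n$, with $U$ unitary, is a real number $\vt$ such that $\det(U)^2=e^{2\pi i\vt}$. If $P$ and $P'$ are transverse, then in a suitable unitary basis $P=\R^n$ and $P'=\bigoplus_j e^{\pi i\beta_j}\R$ with $0<\beta_j<1$. We set $b(P,P')=\sum_j\beta_j$. Thus,
$$0<b(P,P')<n,\qquad b(P',P)=n-b(P,P').$$

\begin{definition}
Let $f:S^n\to N$ be a nodal sphere in a symplectic manifold. A \emph{teardrop} is a map $u$ from the disc to $N$ whose boundary loop is $f\circ p$, where $p:[0,1]\to S^n$ is a path from one preimage of the double point to the other. The order of the two preimages is the \emph{direction} of $u$. Choose a unitary trivialization of $u^*TN$. Let $P_t$ be the tangent plane of $f$ at $p(t)$, and let $\vt_t$ be a continuous choice of its phase. The \emph{degree} of $u$ is
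$$|u|=\vt_1-\vt_0+b(P_1,P_0)-1 .$$
\end{definition}

The number $|u|+1$ is the Maslov index of the loop obtained by rotating $P_1$ back to $P_0$. So $|u|$ is an integer that does not depend on the choices. The degree and the area are invariant under homotopies of teardrops. Reversing the orientation of the disc gives a teardrop $\bar u$ of the opposite direction, with
\begin{equation}\label{reverse-eq}
|\bar u|=n-2-|u| .
\end{equation}

Now let $N=\CP^n$. Since $S^n$ is simply connected, the homotopy classes of teardrops of a given direction form a torsor over $\pi_2(\CP^n)=\Z$. Adding a line raises the area by $1$ and the degree by $2n+2$. In particular, a teardrop in $\CP^n$ is determined up to homotopy by its direction and its degree.

\subsection{Comparing Chern numbers}\label{defect-sec}

Let $X=X_{\bd}(M,L)$, and let $\iota:X\to\CP^n$ be a symplectic embedding with $\iota^*\FS=c\,\om$. The differential of $\iota$ glues $TM$ and $T\CP^n$ to a symplectic vector bundle $E$ on the space $M\cup_X\CP^n$.

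Let $\si$ be a $2$-chain in $M$ with boundary in $X$. A \emph{companion} of $\si$ is a $2$-chain $\si'$ in $\CP^n$ with $\partial\si'=\iota(\partial\si)$. Companions exist because $H_1(\CP^n)=0$. The difference $\si'-\si$ is a cycle in $M\cup_X\CP^n$, and we set
$$\de(\si,\si')=\langle c_1(E),\si'-\si\rangle\in\Z .$$
Adding a line to $\si'$ raises $\de$ by $n+1$. Adding a chain in $X$ to $\si$, and its image to $\si'$, leaves $\de$ unchanged. Hence, the residue of $\de$ defines a homomorphism
\begin{equation}\label{kappa-eq}
\ka:\Z^k\simeq H_2(M,X)\to\Z/(n+1).
\end{equation}
For a class $A\in H_2(M)$ we can take the companion to be zero, so that $\ka(A)\equiv-c_1(M)\cdot A$.

Changing the disc that spans a loop of Lagrangian planes changes the Maslov index by twice the Chern number of the difference. Thus, if $\tau$ is a teardrop in $M$ for a nodal sphere lying in $X$, and $\tau'$ is a teardrop in $\CP^n$ that is a companion of $\tau$, then
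\begin{equation}\label{degree-shift-eq}
|\tau'|=|\tau|+2\de(\tau,\tau').
\end{equation}
The same formula relates the Maslov indices of discs with boundary on an embedded Lagrangian in $X$.

\subsection{Legendrian contact homology in the sphere}

Let $\bS=\{\pi|z|^2=1\}\subset\C^{n+1}$, with the contact form $\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$ and the contact structure $\xi=\ker\lambda$. The form $d\lambda$ is the pull-back of $\FS$ under the Hopf map. For $a=(a_0,\ldots,a_n)\in\R_{>0}^{n+1}$, consider the contact form
$$\alpha_a=\frac{\lambda}{\pi\sum_j a_j|z_j|^2}.$$
Its Reeb flow is the unitary flow $\phi_a^t=\operatorname{diag}(e^{2\pi ia_jt})$.

Assume that the $a_j$ are rationally independent. Then the closed orbits are the covers of the coordinate circles. They are nondegenerate and have Conley--Zehnder index at least $n+2$. So holomorphic planes in the symplectization move in families of dimension at least $2n\ge4$, and they play no role in Legendrian contact homology. We call a Legendrian \emph{generic} if it misses the closed orbits and all its Reeb chords are nondegenerate. This can be achieved by a $C^\infty$-small perturbation.

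We use the following known facts, with coefficients in $\Z/2$.

\begin{thm}\label{LCH-thm}
Let the $a_j$ be rationally independent.

\noindent
(i) A generic Legendrian sphere $\La\subset(\bS,\alpha_a)$ has a Chekanov--Eliashberg algebra. This is the free unital algebra on the Reeb chords of $\La$. It is $\Z$-graded by the Conley--Zehnder index minus one, and its differential has degree $-1$. The set of linearized homologies $\LCH^\eps_*(\La)$, where $\eps$ runs over the graded augmentations, depends only on the Legendrian isotopy class of $\La$.

\noindent
(ii) Let $\La^1\subset(\R^{2n+1},dz-y\,dx)$ be a generic Legendrian sphere. Let $\La^s\subset\bS$ be its image under $(x,y,z)\mapsto(sx,sy,s^2z)$, placed in a Darboux chart for $\alpha_a$ centered at a point whose Reeb orbit is not closed, and perturbed slightly so as to be generic. For small $s$, the chords of $\La^s$ that stay in the chart generate a dg-subalgebra. For a suitable almost complex structure, it is the Chekanov--Eliashberg algebra of $\La^1\subset\R^{2n+1}$.

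\noindent
(iii) For a Legendrian sphere $\La^1\subset\R^{2n+1}$ and any graded augmentation $\eps$ of its algebra, one has $\LCH^\eps_n(\La^1)\neq0$.
\end{thm}

The theory in $\R^{2n+1}$ is due to Ekholm, Etnyre and Sullivan \cite{EES}. For (i), see \cite{Ekholm} and \cite[Sec.\ 4]{BEE}. Part (ii) is the usual computation in a Darboux ball, as in \cite[Sec.\ 7]{BEE}; the comparison with the discs of \cite{EES} is made in \cite{DR}. Part (iii) is the existence of the fundamental class \cite[Thm.\ 5.5]{EESa}.

\section{Nodal spheres in projective space}

\subsection{Degrees of Reeb chords}

Let $\La\subset\bS$ be a Legendrian sphere. For $x\in\La$, the plane $\R x\oplus T_x\La\subset\C^{n+1}$ is Lagrangian. Since $\La$ is simply connected, we can choose its phase $\vt(x)$ continuously in $x$.

\begin{lem}
Let $\ga$ be a nondegenerate chord of $\alpha_a$ of length $T$, going from $x\in\La$ to $y=\phi_a^T(x)\in\La$. Then its degree is
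\begin{equation}\label{chord-degree-eq}
|\ga|=\vt(x)-\vt(y)+2T\sum_ja_j+b\bigl(\phi_a^T(T_x\La),T_y\La\bigr)-1,
\end{equation}
where $b$ is computed in $\xi_y$. In particular,
\begin{equation}\label{chord-estimate-eq}
|\ga|>2T\sum_ja_j+\vt(x)-\vt(y)-1 .
\end{equation}
\end{lem}

\begin{proof}
By definition, $|\ga|+1$ is the Maslov index of a loop of Lagrangian planes in $\xi$ made of three parts. These are the tangent planes along a path in $\La$ from $y$ to $x$, the image of $T_x\La$ under the flow along $\ga$, and the positive rotation from $\phi_a^T(T_x\La)$ to $T_y\La$. We trivialize $\det\xi$ using $\C x\oplus\xi_x=\C^{n+1}$. The first part changes the phase by $\vt(x)-\vt(y)$. The second changes it by $2T\sum a_j$, because $\det(\phi_a^t)^2=e^{4\pi it\sum a_j}$. The third changes it by $b$, which is positive.
\end{proof}

\subsection{Chords of degree $1$ or $n$}

\begin{prop}\label{chord-prop}
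If the $a_j$ are rationally independent, then every generic Legendrian sphere $\La\subset(\bS,\alpha_a)$ has a Reeb chord of degree $1$ or $n$.
\end{prop}

\begin{proof}
Suppose there is no chord of degree $1$. Then the differential of a generator never has a constant term, so sending all generators to zero defines a graded augmentation $\eps$. It suffices to show that $\LCH_n^\eps(\La)\ne0$, since the linearized complex is spanned by the chords.

The complement of a point in $\bS$ is contactomorphic to $\R^{2n+1}$. By the contact disc theorem \cite[Sec.\ 2.6]{Geiges}, $\La$ is therefore Legendrian isotopic to a sphere $\La^s$ as in Theorem \ref{LCH-thm}(ii), with $s$ as small as we like. The center of the chart lies on a non-closed orbit. Hence, as $s\to0$, the minimal length of a chord of $\La^s$ that leaves the chart tends to infinity.

In the frame $(\partial_{x_j}+y_j\partial_z,\partial_{y_j})$ of $\xi$, the tangent planes of the rescaled sphere do not depend on $s$. So the oscillation of $\vt$ on $\La^s$ stays bounded. By \eqref{chord-estimate-eq}, for small $s$ every chord that leaves the chart has degree greater than $n+1$.

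By Theorem \ref{LCH-thm}(i), we have $\LCH^\eps_*(\La)\simeq\LCH^{\eps'}_*(\La^s)$ for some graded augmentation $\eps'$. By (ii), $\eps'$ restricts to an augmentation of the algebra of $\La^1\subset\R^{2n+1}$. The linearized complex of $\La^1$ is then a subcomplex of that of $\La^s$, and the two agree in degrees at most $n+1$. Thus, they have the same homology in degree $n$, which is nonzero by (iii).
\end{proof}

\subsection{Passing to the Hopf flow}

\begin{proof}[Proof of Theorem \ref{teardrop-thm}]
Let $f:S^n\to\CP^n$ be a nodal sphere. The areas of its teardrops agree modulo $\Z$ up to sign. Assume first that they are not integers.

The pull-back of the connection $\lambda$ to $S^n$ is flat, so $f$ lifts to a Legendrian immersion into $\bS$. The lift is injective. Indeed, otherwise a path between the two preimages of the double point would lift to a Legendrian loop, and a disc spanning this loop would project to a teardrop of area $0$. Let $\La$ be the resulting Legendrian sphere.

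Choose rationally independent vectors $a^{\nu}\to(1,\ldots,1)$, and Legendrian spheres $\La_\nu$, generic for $\alpha_{a^\nu}$, that converge smoothly to $\La$. By Proposition \ref{chord-prop}, after passing to a subsequence, each $\La_\nu$ has a chord $\ga_\nu$ of a fixed degree $r\in\{1,n\}$. Say $\ga_\nu$ goes from $x_\nu$ to $y_\nu$ and has length $T_\nu$.

The phase functions of the $\La_\nu$ can be chosen to converge to that of $\La$, so the $T_\nu$ are bounded above by \eqref{chord-estimate-eq}. They are bounded away from $0$, because $\La$ is embedded and the Reeb field is nowhere tangent to it. So we may assume that $x_\nu\to x$, $y_\nu\to y$ and $T_\nu\to T>0$, where $y=e^{2\pi iT}x$.

If $x=y$, then $T$ is a positive integer, and \eqref{chord-estimate-eq} gives in the limit
$$r\ge 2T(n+1)-1>n,$$
a contradiction. Hence, $x$ and $y$ are the two points of $\La$ over the double point. The limiting chord $\ga$ of the Hopf flow is nondegenerate, because the double point is transverse. Therefore, every term of \eqref{chord-degree-eq} passes to the limit, and $|\ga|=r$.

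Close up $\ga$ by a path in $\La$ from $y$ to $x$, and span the resulting loop by a disc in $\bS$. This disc projects to a teardrop $u$, whose area is $T>0$ by Stokes' theorem. The bundle $\xi$ is the pull-back of $T\CP^n$, and the linearized Hopf flow is the identity under this identification. So the loops of Lagrangian planes that define $|u|$ and $|\ga|$ coincide, and $|u|=r$.

It remains to consider the case when the areas are integers. Choose a function $g$ on $S^n$ that is constant near each of the two preimages of the double point and takes different values there. In a Weinstein neighborhood of $f$, the graph of $t\,dg$ is a nodal sphere $f_t$ for small $t$. Its teardrops correspond to those of $f$. They have the same degrees, and their areas are shifted by a nonzero multiple of $t$. Only finitely many homotopy classes of teardrops have degree $1$ or $n$. By the first case, one of them has positive area for a sequence of nonzero $t$ tending to $0$, and so it has nonnegative area for $f$.
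\end{proof}

\section{Nodal spheres in divisor complements}

\subsection{The local model}\label{local-sec}

Consider the function $q(z)=z_1^2+\ldots+z_n^2$ on $\C^n$. Let $\Omega\subset\C$ be a smoothly embedded closed disc with $0\in\partial\Omega$, whose boundary is straight near $0$. A branch of the square root on $\Omega\setminus\{0\}$ maps $\Omega$ homeomorphically onto a region $\Delta$ with a right angle at $0$. Let $\ga:[0,1]\to\C$ be the counterclockwise parametrization of $\partial\Delta$ that starts at $0$. We set
$$W=\{\ga(t)v \mid t\in[0,1],\ v\in S^{n-1}\subset\R^n\},\qquad \tau=\Delta\times\{0\}\subset\C\times\C^{n-1}.$$

\begin{lem}\label{local-lem}
The set $W$ is the image of a nodal sphere, and $\tau$ is a teardrop of degree $n$ for it. For $\epsilon\notin\partial\Omega$, the quadric $\{q=\epsilon\}$ is disjoint from $W$. Its intersection number with $\tau$ is $1$ if $\epsilon\in\Omega$, and $0$ otherwise.
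\end{lem}

\begin{proof}
The tangent space at $\ga(t)v$ is $\ga'(t)\R v\oplus\ga(t)v^\perp$, where $v^\perp\subset\R^n$, and this plane is Lagrangian. Near $t=0$ and $t=1$ we get small balls in the planes $e^{i\varphi}\R^n$ and $ie^{i\varphi}\R^n$ for some $\varphi$, and these planes are transverse. Since $q(\ga(t)v)=\ga(t)^2$ runs once around $\partial\Omega$, there are no other self-intersections. The statements about quadrics follow, because $q$ maps the interior of $\tau$ biholomorphically onto the interior of $\Omega$.

Along $\partial\tau$, the argument of $\ga'$ increases by $3\pi/2$ and the argument of $\ga$ increases by $\pi/2$. Hence, $\vt_1-\vt_0=\frac32+\frac{n-1}{2}$. Since $b(P_1,P_0)=\frac n2$, we get $|\tau|=n$.
\end{proof}

For $n=2$ we also need the case when $\Omega$ is a disc that does not contain $0$. The same formulas then define an embedded Lagrangian torus $T$ and a disc $\tau$ of Maslov index $2$ with boundary on $T$, and the statements about quadrics hold as before. The circle $\ga(0)S^1\subset T$ bounds the Lagrangian disc
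$$\rho=\{r\ga(0)v\mid 0\le r\le1,\ v\in S^1\}.$$
The disc $\rho$ has Maslov index $0$, and $q$ maps it onto the segment from $0$ to $\ga(0)^2$. The boundaries of $\tau$ and $\rho$ form a basis of $H_1(T)$.

\subsection{The choice of the divisor}

Assume that all $d_i\ge2$, and set $m_i=\lfloor d_i/2\rfloor$. We call a nonzero vector $x\in\Z^k$ \emph{admissible} if $0\le x_i\le m_i$ for all $i$. The vectors $e_i$ are admissible, and so are the vectors $e_i+e_j$ with $i\ne j$. The vector $2e_i$ is admissible when $d_i\ge4$.

\begin{prop}\label{model-prop}
One can choose the metric on $L$, the sections $s_i$ and the constant $C$ so that $X=X_{\bd}(M,L)$ has the following properties.

\noindent
(i) For every admissible $x$, the interior of $X$ contains a nodal sphere $W_x$. It bounds a teardrop $\tau_x$ in $M$ of degree $n$, which has class $x\in H_2(M,X)$ and area less than $1/(d_1+\ldots+d_k)$.

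\noindent
(ii) If $n=2$, then for every $i$ the interior of $X$ contains a Lagrangian torus $T_i$, such that $H_1(T_i)$ has a basis formed by the boundaries of two discs. The first disc lies in $M$, has Maslov index $2$, and has class $e_i$. The second is a Lagrangian disc in $X$ of Maslov index $0$.
\end{prop}

\begin{proof}
Since $L$ is very ample, there are a point $o\in M$ and sections $\ell_0,\ldots,\ell_n$ of $L$ such that the functions $z_j=\ell_j/\ell_0$, $j=1,\ldots,n$, are coordinates centered at $o$. After a linear change, we may assume that a given K\"ahler form in the class $c_1(L)$ is Euclidean at $o$. Its local potential then differs from the Euclidean one by a pluriharmonic function and a term $O(|z|^3)$. Cutting off the latter near $o$ is a $C^2$-small change of the potential. So we can choose the metric on $L$ such that $\om$ is the standard form on a small ball $B$ centered at $o$.

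Choose a small disc $U\subset\C$ centered at $0$, and distinct points $\epsilon_{ij}\in U\setminus\{0\}$, where $1\le i\le k$ and $1\le j\le m_i$. Set
$$s_i^0=\ell_0^{\,d_i-2m_i}\prod_{j=1}^{m_i}\bigl(\ell_1^2+\ldots+\ell_n^2-\epsilon_{ij}\ell_0^2\bigr)\in H^0(M,L^{d_i}).$$
In $B$, the divisor of $s_i^0$ is the sum of the quadrics $\{q=\epsilon_{ij}\}$.

For an admissible $x$, choose a disc $\Omega\subset U$ as in Sec.\ \ref{local-sec} that contains the points $\epsilon_{ij}$ with $j\le x_i$ in its interior and misses the others. Let $W_x$ and $\tau_x$ be given by Lemma \ref{local-lem}. For (ii), take $\Omega$ to be a small disc around $\epsilon_{i1}$, and choose $\ga(0)$ so that the segment from $0$ to $\ga(0)^2$ misses all the points $\epsilon_{lj}$. If $U$ is small enough, then all these sets lie in $B$ and the area bound holds.

The spheres, the tori and the Lagrangian discs form a compact set $K$ on which no $s_i^0$ vanishes. By Bertini's theorem, there are sections $s_i$ arbitrarily close to $s_i^0$ whose zero loci are smooth and cross normally. These zero loci still miss $K$, and they have the same intersection numbers with the discs. It remains to take $C$ so large that $K$ lies in the interior of $X$.
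\end{proof}

\section{Matching the two embeddings}

In Sec.\ \ref{alternatives-sec}--\ref{positivity-sec} we assume that all $d_i\ge2$ and that $X=X_{\bd}(M,L)\subset M$ is as in Proposition \ref{model-prop}. We fix a symplectic embedding $\iota:X\to\CP^n$ with $\iota^*\FS=c\,\om$, and we use the notation $\de$ and $\ka$ of Sec.\ \ref{defect-sec}.

\subsection{Three alternatives}\label{alternatives-sec}

\begin{lem}\label{alternatives-lem}
For every admissible $x$, one of the following holds.
\begin{itemize}
\item[(A)] There is a companion teardrop $\tau'$ of $\tau_x$ with $\FS(\tau')\ge0$ and $\de(\tau_x,\tau')=0$.
\item[(B)] The dimension $n$ is even, and $\ka(x)\equiv-\frac{n+2}{2}$.
\item[(C)] The dimension $n$ is odd, and there is a companion teardrop $\tau'$ of $\tau_x$ with $\FS(\tau')\ge0$ and $\de(\tau_x,\tau')=-\frac{n-1}{2}$.
\end{itemize}
Furthermore, (A) holds if and only if $\ka(x)=0$.
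\end{lem}

\begin{proof}
Theorem \ref{teardrop-thm} gives a teardrop $u$ for $\iota(W_x)$ with $\FS(u)\ge0$ and $|u|\in\{1,n\}$.

Suppose that $u$ has the same direction as $\tau_x$. After a homotopy, it is a companion of $\tau_x$. By \eqref{degree-shift-eq} we have $|u|=n+2\de$, which gives (A) if $|u|=n$ and (C) if $|u|=1$.

Otherwise, $\bar u$ is homotopic to a companion of $\tau_x$. By \eqref{reverse-eq} and \eqref{degree-shift-eq} we have $n-2-|u|=n+2\de$. Hence, $|u|$ is even, so $|u|=n$ and $\de=-\frac{n+2}2$. This is (B).

For the last assertion, note that the values of $\ka(x)$ in (B) and (C) are nonzero modulo $n+1$.
\end{proof}

The next lemma uses the additivity of $\ka$ to make (B) rare. For even $n$, let us set
$$\theta:=-\tfrac{n+2}2\in\Z/(n+1).$$
Then $2\theta=-1$, so $\theta$ is a unit.

\begin{lem}\label{even-lem}
Let $n$ be even. Then there is at most one index $i$ with $\ka(e_i)\ne0$. For such an index, $\ka(e_i)=\theta$ and $d_i\in\{2,3\}$.
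\end{lem}

\begin{proof}
By Lemma \ref{alternatives-lem}, $\ka(x)\in\{0,\theta\}$ for every admissible $x$. Since $n+1\ge3$ and $\theta$ is a unit, we have $2\theta\notin\{0,\theta\}$. If $\ka(e_i)=\ka(e_j)=\theta$ with $i\ne j$, then $x=e_i+e_j$ gives a contradiction. If $\ka(e_i)=\theta$ and $d_i\ge4$, then so does $x=2e_i$.
\end{proof}

\subsection{Transplanting homology classes}

\begin{lem}\label{transplant-lem}
For each $i$, let $\tau_i$ be a chain in $M$ that represents $e_i\in H_2(M,X)$, and let $\tau_i'$ be a companion. Set $\de_i=\de(\tau_i,\tau'_i)$ and
$$h=c\Bigl(1-\sum_id_i\,\om(\tau_i)\Bigr)+\sum_id_i\,\FS(\tau'_i).$$
Let $A\in H_2(M)$ and $m=c_1(L)\cdot A$. Then there is a class $A'\in H_2(\CP^n)$ such that
\begin{align}
\deg A'&=mh,\label{area-eq}\\
(n+1)\deg A'&=c_1(M)\cdot A+m\sum_id_i\de_i,\label{chern-eq}\\
\deg D'\cdot\deg A'&=m\sum_id_i\,(\tau'_i\cdot D')\label{intersection-eq}
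\end{align}
for every hypersurface $D'\subset\CP^n$ disjoint from $\iota(X)$.
\end{lem}

\begin{proof}
We have $A\cdot D_i=md_i$. By \eqref{H2-eq}, the class $A$ is represented by a cycle $\si+m\sum d_i\tau_i$, where $\si$ is a chain in $X$. Let $A'$ be the class of the cycle $\iota(\si)+m\sum d_i\tau'_i$. Since
$$\FS(\iota(\si))=c\,\om(\si)=cm\Bigl(1-\sum_i d_i\,\om(\tau_i)\Bigr),$$
we get \eqref{area-eq}. Evaluating $c_1(E)$ on the difference of the two cycles gives \eqref{chern-eq}. Finally, \eqref{intersection-eq} holds because $\iota(\si)$ misses $D'$.
\end{proof}

\begin{prop}\label{rigidity-prop}
Assume that $n$ is odd, or that $n$ is even and $\ka=0$. Then $M\simeq\CP^n$ and $\ka=0$.
\end{prop}

\begin{proof}
By assumption, (B) does not occur. Take $\tau_i=\tau_{e_i}$, and let $\tau'_i$ be given by (A) or (C). Then $\de_i\le0$ and $\FS(\tau_i')\ge0$. The area bound in Proposition \ref{model-prop}(i) shows that $h>0$.

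By \eqref{area-eq}, the class $h\,c_1(L)$ takes integer values on $H_2(M)$. By \eqref{area-eq} and \eqref{chern-eq}, we have
$$c_1(M)=\Bigl((n+1)h-\sum_id_i\de_i\Bigr)c_1(L)$$
in $H^2(M;\R)$. The coefficient is positive, so $M$ is Fano. In particular, $\operatorname{Pic}(M)=H^2(M;\Z)$ is torsion-free. Write $c_1(L)=rH$, where $H$ is a primitive ample class and $r\ge1$. Then $rh$ is a positive integer, and $c_1(M)=tH$ with
$$t=(n+1)rh-r\sum_id_i\de_i\ge n+1 .$$
By the theorem of Kobayashi and Ochiai \cite{KO}, a projective $n$-fold with $c_1=tH$, where $H$ is ample and $t\ge n+1$, is isomorphic to $\CP^n$. It follows that $t=n+1$, and hence all the $\de_i$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general-thm}]
If $n$ is even and all $d_i\ge4$, then $\ka=0$ by Lemma \ref{even-lem}. So Proposition \ref{rigidity-prop} applies in both cases.
\end{proof}

\subsection{Positivity of intersections}\label{positivity-sec}

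Let $D'\subset\CP^n$ be a smooth hypersurface of degree $d'$ that is disjoint from $\iota(X)$.

\begin{lem}\label{inflation-lem}
There is a smooth family of diffeomorphisms $g_t$ of $\CP^n$, for $t\ge0$, with $g_0=\mathrm{id}$, such that $g_t\circ\iota$ is a symplectic embedding for every $t$. Furthermore, for every $2$-chain $\si'$ with boundary in $\iota(X)$, one has
\begin{equation}\label{inflation-eq}
\FS(g_t\si')=\frac{1}{1+t}\Bigl(\FS(\si')+t\,\frac{\si'\cdot D'}{d'}\Bigr).
\end{equation}
\end{lem}

\begin{proof}
Let $s'$ be an equation of $D'$ and set $\psi'=-\frac1{d'}\log\|s'\|^2$, so that $dd^c\psi'=\FS$ away from $D'$. Choose a smooth convex function $\chi$ on $\R$ that vanishes on a neighborhood of $(-\infty,\max_{\iota(X)}\psi']$ and has derivative $1$ near $+\infty$. The function $\chi(\psi')-\psi'$ is constant near $D'$. Hence,
$$\eta=\FS+dd^c\bigl(\chi(\psi')-\psi'\bigr)$$
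is a smooth closed form on $\CP^n$ that is cohomologous to $\FS$. Away from $D'$ it equals $dd^c\chi(\psi')$. So it is semipositive, and it vanishes near $\iota(X)$. By Stokes' theorem and the Poincar\'e--Lelong formula,
$$\eta(\si')=\FS(\si')-\int_{\partial\si'}d^c\psi'=\frac{\si'\cdot D'}{d'} .$$

The forms $\om_t=(\FS+t\eta)/(1+t)$ are K\"ahler and have constant cohomology class. Moser's argument gives an isotopy $g_t$ with $g_t^*\FS=\om_t$. This proves \eqref{inflation-eq}, and we have $(g_t\circ\iota)^*\FS=\frac{c}{1+t}\,\om$.
\end{proof}

Being integers, the numbers $\de(\si,g_t\si')$ computed for the embeddings $g_t\circ\iota$ do not depend on $t$. In particular, all these embeddings have the same homomorphism $\ka$.

\begin{prop}\label{positivity-prop}
Assume that $\ka(e_i)=0$. Let $\tau'_i$ be a companion teardrop of $\tau_{e_i}$ with $\de(\tau_{e_i},\tau'_i)=0$. Then $\tau'_i\cdot D'\ge0$.
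\end{prop}

\begin{proof}
By Lemma \ref{alternatives-lem}, alternative (A) holds for $x=e_i$ and for each of the embeddings $g_t\circ\iota$. The teardrop it provides has the same direction and the same degree as $g_t\tau_i'$, so the two are homotopic. Hence, $\FS(g_t\tau'_i)\ge0$ for all $t$. Now let $t\to\infty$ in \eqref{inflation-eq}.
\end{proof}

\subsection{Proof of the main theorem}

Here we prove Theorem \ref{main-thm}.

\subsubsection{Construction of embeddings}

Suppose that $d'_j=\sum_ia_{ji}d_i$ with $a_{ji}\in\Z_{\ge0}$. Realize $X_{\bd}$ inside $(\CP^n,\FS)$ using sections $s_i$. The polynomial $\prod_is_i^{a_{ji}}$ has degree $d'_j$ and does not vanish on the compact set $X_{\bd}$. Small generic perturbations of these polynomials define a normal crossing divisor with smooth components of degrees $\bd'$, and this divisor still misses $X_{\bd}$. Hence, $X_{\bd}\hra X_{\bd'}$.

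\subsubsection{The obstruction}

Conversely, suppose that $X_{\bd}\hra X_{\bd'}$. If some $d_i=1$, then $\langle\bd\rangle=\Z_{\ge0}$ and there is nothing to prove. So we assume that all $d_i\ge2$, and we take $M=\CP^n$, $L=\mathcal{O}(1)$ and $X=X_{\bd}$ as in Proposition \ref{model-prop}. For any entry $d'$ of $\bd'$, we have a symplectic embedding $\iota:X\to\CP^n$ that misses a smooth hypersurface $D'$ of degree $d'$. We have to show that $d'\in\langle\bd\rangle$.

Assume first that $\ka=0$. Take $\tau_i=\tau_{e_i}$, and choose companion teardrops $\tau'_i$ with $\de_i=0$. We apply Lemma \ref{transplant-lem} to the class $A$ of a line. By \eqref{chern-eq} we have $\deg A'=1$, so \eqref{intersection-eq} becomes
$$d'=\sum_id_i\,(\tau'_i\cdot D').$$
The coefficients are nonnegative by Proposition \ref{positivity-prop}. Hence, $d'\in\langle\bd\rangle$.

Now assume that $\ka\ne0$. Then $n$ is even by Proposition \ref{rigidity-prop}. By Lemma \ref{even-lem}, after reordering we have $\ka(e_1)=\theta$, $d_1\in\{2,3\}$, and $\ka(e_i)=0$ for $i\ge2$. The line has class $\sum d_ie_i$ in $H_2(M,X)$, and its Chern number is $n+1$. So
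$$d_1\theta=\ka\Bigl(\sum_id_ie_i\Bigr)=0 .$$
Since $\theta$ is a unit, $n+1$ divides $d_1$. This forces $n=2$ and $d_1=3$. In particular, the proof is complete for $n\ge3$.

\subsubsection{Case $n=2$, $d_1=3$, $\ka(e_1)\equiv-2$}

In the remaining case we use the following result, which is stated in \cite{CM} for all dimensions.

\begin{thm}[{\cite[Thms.\ 1.1 and 1.2]{CM}}]\label{CM-thm}
Every Lagrangian torus in $(\CP^2,\FS)$ bounds a disc of Maslov index $2$ whose area lies in $(0,\frac13]$.
\end{thm}

Let $T_1\subset X$ be the torus from Proposition \ref{model-prop}(ii). Let $\tau_1$ be its disc of Maslov index $2$, and let $\rho\subset X$ be its Lagrangian disc. Since $\ka(e_1)\equiv-2$, there is a companion disc $\tau'_1$ of $\tau_1$ with $\de_1=-2$. Its Maslov index is $2+2\de_1=-2$. Let us set
$$\mu=-\tau'_1\cdot D'.$$

We claim that $2\mu\le d'$. Consider the Lagrangian torus $g_t\iota(T_1)$, with $g_t$ as in Lemma \ref{inflation-lem}. Its relative homology group $H_2(\CP^2,g_t\iota(T_1))$ is generated by three classes. The first is the line, of Maslov index $6$ and area $1$. The second is $-g_t\tau'_1$, of Maslov index $2$; we denote its area by $a_t$. The third is $g_t\iota(\rho)$, of Maslov index $0$ and area $0$.

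A class of Maslov index $2$ contains the first generator $j$ times and the second $1-3j$ times, for some $j\in\Z$. Its area is therefore
$$a_t-j(3a_t-1).$$
Suppose that $a_t\ge\frac12$. Then this area is at least $\frac12$ for $j\le0$, and at most $1-2a_t\le0$ for $j\ge1$. This contradicts Theorem \ref{CM-thm}. Hence, $a_t<\frac12$ for all $t$. By \eqref{inflation-eq} we have $a_t\to\mu/d'$ as $t\to\infty$, which proves the claim.

For $i\ge2$, take $\tau_i=\tau_{e_i}$ and choose companion teardrops $\tau'_i$ with $\de_i=0$. By Proposition \ref{positivity-prop}, the number
$$Y=\sum_{i\ge2}d_i\,(\tau'_i\cdot D')$$
belongs to $\langle\bd\rangle$. We again apply Lemma \ref{transplant-lem} to the class of a line. Now \eqref{chern-eq} reads $3\deg A'=3+3\cdot(-2)$, so $\deg A'=-1$. Then \eqref{intersection-eq} gives $-d'=-3\mu+Y$. Therefore,
$$d'=2Y+3(d'-2\mu).$$
Since $d_1=3$ and $d'-2\mu\ge0$, we conclude that $d'\in\langle\bd\rangle$. \qed

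\begin{thebibliography}{99}

\bibitem{BC} P.~Biran, K.~Cieliebak, \emph{Symplectic topology on subcritical manifolds}, Comment. Math. Helv. 76 (2001).

\bibitem{BEE} F.~Bourgeois, T.~Ekholm, Y.~Eliashberg, \emph{Effect of Legendrian surgery}, Geom. Topol. 16 (2012).

\bibitem{CE} K.~Cieliebak, Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem{CM} K.~Cieliebak, K.~Mohnke, \emph{Punctured holomorphic curves and Lagrangian embeddings}, Invent. Math. 212 (2018).

\bibitem{DR} G.~Dimitroglou Rizell, \emph{Lifting pseudo-holomorphic polygons to the symplectisation of $P\times\R$ and applications}, Quantum Topol. 7 (2016).

\bibitem{Ekholm} T.~Ekholm, \emph{Rational symplectic field theory over $\Z_2$ for exact Lagrangian cobordisms}, J. Eur. Math. Soc. 10 (2008).

\bibitem{EEMS} T.~Ekholm, Y.~Eliashberg, E.~Murphy, I.~Smith, \emph{Constructing exact Lagrangian immersions with few double points}, Geom. Funct. Anal. 23 (2013).

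\bibitem{EESa} T.~Ekholm, J.~Etnyre, J.~Sabloff, \emph{A duality exact sequence for Legendrian contact homology}, Duke Math. J. 150 (2009).

\bibitem{EES} T.~Ekholm, J.~Etnyre, M.~Sullivan, \emph{The contact homology of Legendrian submanifolds in $\R^{2n+1}$}, J. Differential Geom. 71 (2005).

\bibitem{ES} T.~Ekholm, I.~Smith, \emph{Exact Lagrangian immersions with a single double point}, J. Amer. Math. Soc. 29 (2016).

\bibitem{GS} S.~Ganatra, K.~Siegel, \emph{On the embedding complexity of Liouville manifolds}, J. Differential Geom. 127 (2024), arXiv:2012.04627.

\bibitem{Geiges} H.~Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem{KO} S.~Kobayashi, T.~Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973).

\bibitem{LM} F.~Lalonde, D.~McDuff, \emph{The classification of ruled symplectic $4$-manifolds}, Math. Res. Lett. 3 (1996).

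\bibitem{MZ} A.~Moreno, Z.~Zhou, \emph{A landscape of contact manifolds via rational SFT}, arXiv preprint, 2020.

\bibitem{Sei-graded} P.~Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France 128 (2000).

\bibitem{Sei-biased} P.~Seidel, \emph{A biased view of symplectic cohomology}, Current Developments in Mathematics 2006, International Press, 2008.

\end{thebibliography}

\end{document}
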